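# A constant-factor approximation for minimum-cost 2-connected subgraphs with $k$ terminals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $O(1)$-approximation for finding a minimum-cost 2-vertex-connected subgraph with at least $k$ terminals. The best previous ratio was $O(\log n\log k)$. The result extends to weighted terminals and to 2-edge-connectivity. The main step rounds the natural LP to a random 2-connected subgraph that loses a constant factor in cost and nothing in the probability of containing any vertex.

## 1. Introduction

In $k$-2VC we are given an $n$-vertex undirected graph with nonnegative edge costs, a set of $\ell$ terminals, and an integer $k$. We seek a cheapest 2-vertex-connected subgraph containing at least $k$ terminals. In the *quota* version, vertices have weights $w\ge0$ and the subgraph must have weight at least $Q$. The analogue for 2-edge-connectivity, in which edges may not be duplicated, is $k$-2EC.

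**Previous results.**

- Chekuri and Korula [1] gave ratio $O(\log\ell\log k)$ for $k$-2VC and $O(\log^2 n)$ for the quota version. They asked whether ratio "$O(\log n)$ or better" is possible.
- Nutov [2] obtained ratios $O(\sigma\log k)$ and $O(\sigma\log n)$ for these two problems, where $\sigma$ is the stretch of probabilistic spanning-tree embeddings. With the recently announced bound $\sigma=O(\log n)$ [3], these become $O(\log n\log k)$ and $O(\log^2 n)$.
- For $k$-2EC, Lau, Naor, Salavatipour and Singh [4] gave ratio $O(\log n\log k)$. Khani and Salavatipour [5] improved this to a single logarithm.
- Safari and Salavatipour [6] gave a constant ratio for the edge version with metric costs.

To my knowledge, no sublogarithmic ratio was known for any of these problems with general costs.

**Theorem 1.** *The quota version of $k$-2VC, and hence $k$-2VC itself, has a deterministic polynomial-time $O(1)$-approximation. This also holds if the solution must contain a prescribed edge.*

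The spanning case is APX-hard (see [1]), so only the value of the constant can be improved unless P = NP. Our constant is very large (the proof gives $10^{10}$), and we have not tried to optimize it.

### The rounding theorem

Subdivide every input edge once, splitting its cost, and call the result $G=(V,E)$, with costs $c$. A vertex is *thin* if it has degree 2 in $G$. Fix a thin root $r$. A *rooted subgraph* is a 2-connected subgraph containing $r$, or the single vertex $r$.

A *fractional solution* is a pair $x\in\mathbb Q_{\ge0}^E$, $y\in[0,1]^V$ with $y_r=1$ and the following property. For each $v\ne r$ there is a nonnegative weighting $\mu_v$ of the cycles through $r$ and $v$ that has total weight $y_v$ and puts load at most $x_e$ on each edge $e$. Write $c(x)=\sum_e c_ex_e$.

By integrality of flows, $\mu_v$ exists exactly when $2y_v$ units can be sent from $v$ to $r$ with at most $y_v$ through each other vertex and at most $\min(x_e,y_v)$ through each edge $e$. So fractional solutions are described by a polynomial-size LP, and the $\mu_v$ can be computed.

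**Theorem 2.** *Let $\alpha=1.5\cdot10^7$. Given a fractional solution $(x,y)$, one can compute in polynomial time an explicit distribution over rooted subgraphs $H$ such that*
$$\mathbb E\,c(H)\le\alpha\,c(x)\qquad\text{and}\qquad \Pr[v\in H]\ge y_v\quad\text{for all }v.$$

This is a 2-connected analogue of the tree decomposition that follows from Bang-Jensen, Frank and Jackson [7].

**Corollary 3.** *The following problems have polynomial-time $O(1)$-approximations.*

1. *$k$-2EC and its quota version.*
2. *The prize-collecting rooted subgraph problem with penalties $\pi$, with the Lagrangian-multiplier-preserving guarantee $c(H)+\alpha\,\pi(V\setminus V(H))\le\alpha\,\mathrm{OPT}$.*
3. *Finding a cycle with at least two terminals that minimizes cost divided by terminal weight.*

Chekuri and Korula identified the lack of a guarantee like (2) as the obstacle to a constant ratio. They proved ratio $O(\log\ell)$ for (3) and asked for a constant.

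**Plan.** Order the vertices by decreasing $y$. Sections 3–5 produce a cheap fractional family of 2-connected subgraphs in which each $v$ appears, with weight $y_v$, together with an earlier vertex. Section 6 glues these subgraphs together starting from the root, proving Theorem 2. Section 7 gives a pruning lemma with constant loss, and Section 8 finishes the proofs.

## 2. Tools

Cycles are simple, and "2-connected" means 2-vertex-connected. The union of two 2-connected subgraphs that share two vertices is 2-connected. In particular, this holds if they share a thin vertex, since they then share its edges. Adding a path whose two ends lie in a 2-connected graph preserves 2-connectivity.

We use four known results. Each has a polynomial-time algorithm.

**(T1) Fleischer, Jain and Williamson [8].** Suppose that for each pair in a given list of vertex pairs there is a probability distribution on cycles through that pair with edge marginals at most $x$. Then one can find a subgraph of cost at most $2c(x)$ in which each listed pair lies on a cycle. This is their LP-relative 2-approximation for vertex-connectivity requirements in $\{0,1,2\}$, applied to the feasible point $\min(x,1)$.

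**(T2) Seymour [9].** A vector $g\ge0$ on the edges of a graph is a nonnegative combination of cycles if and only if $g(e)\le g(D\setminus\{e\})$ for every cut $D$ and every $e\in D$. These inequalities can be separated by minimum cuts, so the combination can be computed [10].

**(T3) Jaeger [11].** Every bridgeless graph is the union of three even subgraphs, that is, subgraphs with all degrees even.

**(T4) Gomory–Hu trees for symmetric submodular functions** (see [12]). For such a function $f$ on a set $T$, there is a tree on $T$ with the following property. Give each tree edge the $f$-value of the bipartition it defines. Then the minimum $f$-value of a set separating $s$ from $t$ equals the least value on the tree path from $s$ to $t$.

**Explicit distributions.** We will modify distributions step by step. The analysis tracks only the expected cost and lower bounds, of polynomial bit length, on polynomially many expectations. After each step, we minimize the expected cost over the current support subject to these bounds, and keep a basic optimal solution. All distributions therefore have polynomial size, and the algorithms are deterministic.

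## 3. Expanding vertices

A *flag* is a pair $(v,e)$ where $v$ is an end of the edge $e$. An *element* is a vertex or an edge. For an element $z$, let $h(z)$ be the set of flags involving $z$.

Suppose each vertex $v$ has a laminar family $\mathcal L_v$ of nonempty proper subsets of $h(v)$. A cycle *splits* $S\in\mathcal L_v$ if exactly one of its flags lies in $S$.

The *expansion* $G^*$ replaces each $v$ by the inclusion tree of $\mathcal L_v\cup\{h(v)\}$. Each original edge $e$ at $v$ is attached to the smallest set containing $(v,e)$. Let $e_S$ be the tree edge from $S$ to its parent.

- **(E1)** Every cycle of $G$ lifts to a cycle of $G^*$ with the same original edges. The lift contains $e_S$ exactly when the cycle splits $S$.
- **(E2)** The original edges of an even subgraph $Z$ of $G^*$ form an even subgraph of $G$. Partition them into cycles in any way. If $e_S\in Z$, then one of these cycles splits $S$.

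For (E2), note that $Z$ has an even number of edges leaving the subtree rooted at $S$. If one of them is $e_S$, then $Z$ uses an odd number of flags in $S$.

**Lemma 4.** *Given a fractional solution and families $\mathcal L_v$, one can compute a weighting $\mu$ of the cycles of $G$, with load at most $x$, such that for every $t\ne r$:*

- *each edge has at least as much load under $\mu$ as under $\mu_t$;*
- *each set $S$ is split by at least as much weight under $\mu$ as under $\mu_t$.*

*Proof.* Let $g^t$ be the load of the lift of $\mu_t$ to $G^*$, and let $g=\max_t g^t$ coordinatewise. Given a cut $D$ and $e\in D$, choose $t$ attaining the maximum at $e$. Then
$$g(e)=g^t(e)\le g^t(D\setminus\{e\})\le g(D\setminus\{e\}).$$
By (T2), $g$ is a combination of cycles of $G^*$. Apply (E2) to each of them. ∎

## 4. The variation of two-path distances

A *system* $\Gamma$ assigns a set of flags $\Gamma(v)\supseteq h(v)$ to each vertex, and assigns $\Gamma(e)=h(e)$ to each edge. The *base system* is $\Gamma=h$.

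A *step* with *label* $z$ is a triple $(a,z,b)$ with $a,b\in\Gamma(z)$, where $a=b$ is allowed. It costs $c_z$ if $z$ is an edge and $0$ otherwise. A *walk* is a sequence of consecutive steps, possibly empty. A *trail* is a walk with distinct labels. Every cycle of $G$ is a closed trail in the base system.

For a function $\phi$ on flags, let $\operatorname{var}_\phi(P)$ be the sum of $|\phi(a)-\phi(b)|$ over the steps of $P$.

Fix a vertex $t$ with $\Gamma(t)=h(t)$. A set $F\subseteq E$ *secures* a flag $a$ to $t$ if, for every element $z\ne t$, there is a walk from $h(t)$ to $a$ with labels in $(V\cup F)\setminus\{z\}$. Let $D(a)$ be the minimum cost of such a set, or $\infty$ if none exists. Thus $D=0$ on $h(t)$.

To compute $D$, build a directed network with a node for each flag and the following additions.

- A source $o$ has two parallel zero-cost arcs to each flag of $h(t)$.
- Each element $z\ne t$ has an arc $z^-\to z^+$ carrying the cost of $z$. It also has zero-cost arcs $a\to z^-$ and $z^+\to a$ for all $a\in\Gamma(z)$.

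By Menger's theorem, $D(a)$ is the minimum cost of two arc-disjoint paths from $o$ to $a$. Joining the first flags of these paths by a step labelled $t$ gives a closed trail of cost $D(a)$ that visits $a$ and has $t$ as a label.

Two flags are *twins* if both lie in $\Gamma(u)\cap\Gamma(v)$ for distinct vertices $u,v$. Twins remain joined whichever label is forbidden, so they have the same value of $D$. An edge is *redundant* if its two flags are twins. Redundant edges are never needed to secure a flag. Hence $D$ is unchanged if their costs are set to zero. Let $c'$ denote the resulting costs.

**Lemma 5.** *Let $R\ge0$ and $\phi=\min(D,R)$. Every trail $P$ satisfies $\operatorname{var}_\phi(P)\le6c'(P)+2R$. If $P$ is closed, then $\operatorname{var}_\phi(P)\le6c'(P)$.*

Inequality (1) below is the one behind the disjoint-paths algorithm of Suurballe and Tarjan [13].

*Proof.* Use the costs $c'$ in the network. The flags of $P$ are either all reachable from $o$ or all unreachable. In the second case $\phi$ is constant on $P$. So we may restrict the network to reachable nodes.

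Let $d$ be the distance from $o$, and let $\mathcal T$ be a shortest-path arborescence. The reduced costs $\bar c(uv)=c'(uv)+d(u)-d(v)$ are nonnegative and vanish on $\mathcal T$. Let $\Delta(v)$ be the minimum reduced cost of two arc-disjoint paths from $o$ to $v$, with $\Delta(o)=0$. On flags, $D=2d+\Delta$.

Fix $\rho\ge0$ and call a node *high* if $\Delta>\rho$. Let $X$ be a component of the subforest of $\mathcal T$ induced by the high nodes. Exactly one arc of $\mathcal T$ enters $X$. We claim that every other arc $uv$ entering $X$ satisfies
$$\rho<\Delta(v)\le\rho+\bar c(uv).\tag{1}$$

Let $p$ be the first node outside $X$ on the undirected tree path from $v$ to $u$. Then $\Delta(p)\le\rho$. Let $J$ be a cheapest pair of arc-disjoint paths to $p$, empty if $p=o$. Every node set $Y$ with $v\in Y$ and $o\notin Y$ is entered by two arcs of $J\cup\mathcal T\cup\{uv\}$:

- If $p\in Y$, two arcs of $J$ enter $Y$.
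- If $u\notin Y$, then $uv$ and a tree arc enter $Y$.
- If $p\notin Y$ and $u\in Y$, then $u$ and $v$ lie in different components of $\mathcal T[Y]$. Each component is entered by a tree arc from outside $Y$.

Menger's theorem now gives (1).

A *run* is a maximal interval of consecutive high flags of $P$ that has a non-high flag on both sides. Let $n(\rho)$ be the number of runs. Given a run, choose a component $X$ that it meets, and a maximal subinterval of the run lying in $X$.

Direct the two steps bordering this subinterval towards it. Neither has label $t$, because $\Delta=0$ on $h(t)$. Each therefore corresponds to a three-arc path in the network, and this path contains an arc entering $X$. The two steps have different labels, so the two entering arcs differ. At least one of them satisfies (1). Charge the run to that arc of that directed step.

Different runs charge different directed steps. By (1), an arc $uv$ of a directed step is charged for a set of values $\rho$ of measure at most $\bar c(uv)$. The reduced costs of the two directions of a step add up to twice its cost. Hence
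$$\int_0^\infty n(\rho)\,d\rho\le2c'(P).$$

At most $2n(\rho)+2$ steps have exactly one high end, and at most $2n(\rho)$ if $P$ is closed. Integrating over $[0,R]$ bounds the variation of $\min(\Delta,R)$ by $4c'(P)+2R$, without the last term if $P$ is closed. The variation of $2d$ is at most $2c'(P)$. Since $\phi=\min\{R,\ 2d+\min(\Delta,R)\}$, the lemma follows. ∎

## 5. A fractional family of 2-connected subgraphs

Fix a fractional solution $(x,y)$ and any linear order on $V$ with $r$ first. For a 2-connected subgraph $K$, let $V^-(K)$ consist of all vertices of $K$ except the first. Given $q\in\mathbb Q_{\ge0}^V$ with $q_r=0$, call $K$ *profitable* if $c(K)<q(V^-(K))$.

**Lemma 6.** *If $\sum_v q_vy_v>468\,c(x)$, a profitable subgraph can be found in polynomial time.*

*Proof.* We repeatedly use the following test. Suppose any two vertices of a nonempty set $A$ lie on a common cycle in an edge set $F$. If $|A|\ge2$, then $A$ lies in one 2-connected block of $F$. Indeed, take the block containing two vertices of $A$. Any vertex outside this block can be separated from one of the two by deleting at most one vertex.

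If the block is profitable, we return it. Otherwise, and trivially when $|A|=1$,
$$q(A)-\max_{v\in A}q_v\le c(F),\qquad\text{and}\qquad q(A)\le c(F)\ \text{ if }r\in A.\tag{2}$$
We describe a polynomial-time procedure and show that, if none of its tests succeeds, then $\sum_v q_vy_v\le468\,c(x)$.

List the vertices with positive $q$ as $t_1,\dots,t_m$, so that $q_i:=q_{t_i}$ is nondecreasing. Start with the base system $\Gamma_1$. For $i=1,\dots,m$, let $D_i$ be the function $D$ for the system $\Gamma_i$ and the vertex $t_i$. Put
$$B_i=\{a:D_i(a)\le q_i/8\},\qquad R_i=q_i/72,\qquad\phi_i=\min(D_i,R_i).$$
Obtain $\Gamma_{i+1}$ from $\Gamma_i$ by setting $\Gamma_{i+1}(t_i)=B_i$.

**Step 1: realizing trails in $G$.** By induction on $i$, we construct for each $a\in B_i$ a set $F_i(a)$ that secures $a$ to $t_i$ *in the base system* and satisfies
$$c(F_i(a))\le2D_i(a).\tag{3}$$

Suppose this is done for all $j<i$, and let $W$ be a closed trail in $\Gamma_i$. Let $F(W)$ consist of the edge labels of $W$, together with $F_j(a)\cup F_j(b)$ for each step $(a,t_j,b)$ of $W$ with $j<i$. Then:

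> $(*)$ In the base system, $F(W)$ secures every flag of $W$ to every vertex label of $W$. Any two vertex labels of $W$ lie on a common cycle in $F(W)$.

To see this, forbid an element $z$. A step $(a,t_j,b)$ with $j<i$ and $t_j\ne z$ can be replaced by a base walk avoiding $z$. This walk goes from $a$ to $h(t_j)$, takes a step labelled $t_j$, and continues to $b$. All other steps with label different from $z$ are already base steps.

At most one step of the closed trail has label $z$. So all flags of $W$, and the sets $h(v)$ for all vertex labels $v\ne z$, remain joined. This proves the first assertion. The second follows from Menger's theorem in the vertex–edge incidence graph of $(V,F(W))$.

Now let $a\in B_i$. Take a closed trail $W$ in $\Gamma_i$ of cost $D_i(a)$ that visits $a$ and has label $t_i$. Set $F_i(a)=F(W)$. Let $A$ be the set of labels $t_j$ of $W$ with $j<i$. By (3) for smaller indices,
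$$c(F(W))\le D_i(a)+q(A)/2.$$
Applying (2) to $A\cup\{t_i\}$ gives $q(A)\le c(F(W))$. These two inequalities prove (3).

We also have
$$B_i\cap h(r)=\varnothing.\tag{4}$$
Otherwise some $F_i(a)$ would contain a cycle through $t_i$ and $r$ of cost at most $q_i/4$, contradicting (2).

**Step 2: one family of cycles for all vertices.** Let $\mathcal L_v$ consist of the nonempty proper subsets of $h(v)$ of the form
$$h(v)\cap\{a:D_i(a)\le\rho\},\qquad 1\le i\le m,\quad 0\le\rho<R_i.$$

This family is laminar. Sets with the same index are nested. Consider indices $j<i$. If $v=t_j$, then index $j$ contributes no proper subset. If $v\ne t_j$, the flags in $B_j\cap h(v)$ lie in $\Gamma_i(t_j)\cap\Gamma_i(v)$. They are twins, so $D_i$ is constant on them. Hence each set of index $j$ is contained in, or disjoint from, each set of index $i$.

Take $\mu$ from Lemma 4. For any weighting of cycles, the total variation of $\phi_i$ is a fixed nonnegative linear combination of the edge loads and the weights splitting the sets in the families $\mathcal L_v$. By (4), $\phi_i$ takes both values $0$ and $R_i$ on each cycle of $\mu_{t_i}$. Therefore
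$$\sum_C\mu(C)\operatorname{var}_{\phi_i}(C)\ \ge\ \sum_C\mu_{t_i}(C)\operatorname{var}_{\phi_i}(C)\ \ge\ 2R_i\,y_{t_i}.\tag{5}$$

**Step 3: cutting the cycles.** We maintain a weighted collection of closed trails, initially the cycles of $\mu$. At the start of round $i$, they are trails in $\Gamma_i$.

In round $i$, consider each trail $W$ that has a flag outside $B_i$. A *visit* is a maximal subtrail of $W$ with all its flags in $B_i$; it may be a single flag. A visit is *deep* if it contains a flag with $D_i<R_i$. If $W$ has $N\ge1$ deep visits, do the following.

1. Cut $W$ once in each deep visit, at a flag with $D_i<R_i$. If $W$ has a step labelled $t_i$, that step lies in a deep visit, and we make the cut in that visit by deleting the step.
2. Close each of the $N$ resulting pieces with a *new step* labelled $t_i$. Give each closed piece the weight of $W$.

All other trails are left unchanged. The result is a collection of closed trails in $\Gamma_{i+1}$.

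Edge steps and new steps are never deleted or duplicated. In particular, edge loads remain at most $x$. The total weighted variation of any function never decreases: when a step is deleted, the $N$ new steps form a walk between its ends.

Let $W'$ be a trail created in round $i$, and let $A$ be the set of labels of all its new steps, including those from earlier rounds. Then $t_i\in A$, and $q_i$ is the largest value of $q$ on $A$.

The trail $W'$ contains a flag outside $B_i$. By $(*)$, $F(W')$ secures this flag to $t_i$ in the base system, and hence in $\Gamma_i$. Thus $c(F(W'))>q_i/8$. Together with (2), this gives
$$q(A)\le9\,c(F(W')).$$
Both flags of a new step labelled $t_j$ have $D_j<R_j$. Both flags of an original step labelled $t_j$ have $D_j=0$. So (3) gives
$$c(F(W'))\le c(W')+\sum_{t_j\in A}4R_j=c(W')+q(A)/18.$$
Combining the last two inequalities,
$$q(A)\le18\,c(W').\tag{6}$$

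In particular, every created trail contains an edge step. Each initial cycle therefore has at most $|E|$ descendants at any time, and the procedure takes polynomial time.

Let $n_i$ be the total weight of the new steps labelled $t_i$. This equals the weighted number of deep visits in round $i$. Summing (6) over the final trails gives
$$\sum_i q_in_i\le18\,c(x).\tag{7}$$

**Step 4: accounting.** Let $E_i$ be the set of edges $e$ with $h(e)\subseteq B_i$ that are not redundant in $\Gamma_i$. Once $h(e)$ lies in two sets $B_j$, the edge $e$ is redundant in all later systems. So each edge belongs to at most two sets $E_i$.

Consider the collection at the start of round $i$, and apply Lemma 5 in $\Gamma_i$.

- On a trail lying entirely in $B_i$, the variation of $\phi_i$ is at most six times the cost of its edges in $E_i$.
- On any other trail, $\phi_i$ changes only within deep visits and on the steps bordering them. A deep visit contributes at most $2R_i$ plus six times the cost of its edges in $E_i$. Its two bordering steps contribute at most $2R_i$ more.

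Total variation has not decreased since the start, so (5) gives
$$2R_i\,y_{t_i}\le6\sum_{e\in E_i}c_ex_e+4R_in_i.$$
Sum over $i$ and use (7):
$$\frac1{36}\sum_i q_iy_{t_i}\le12\,c(x)+\frac1{18}\sum_i q_in_i\le13\,c(x).\qquad\blacksquare$$

We now apply the ellipsoid argument of Carr and Vempala [14].

**Lemma 7.** *One can compute in polynomial time weights $\lambda_K\ge0$ on 2-connected subgraphs such that*
$$\sum_K\lambda_Kc(K)\le470\,c(x),\qquad\sum_{K:\,v\in V^-(K)}\lambda_K\ge y_v\quad\text{for all }v\ne r.$$

*Proof.* If $c(x)=0$, take $\lambda=\sum_v\mu_v$. Otherwise consider the following inequalities in the variables $q_v$, $v\ne r$:
$$q\ge0,\qquad \sum_v q_vy_v\ge470\,c(x),\qquad q(V^-(K))\le c(K)\ \text{ for all }K.$$
By Lemma 6, we can find a violated inequality for every $q$. The ellipsoid method [10] therefore produces an infeasible subsystem involving polynomially many subgraphs $K$.

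Subject to $q\ge0$ and the constraints for these subgraphs, the maximum of $\sum_v q_vy_v$ is less than $470\,c(x)$. An optimal solution of the dual of this LP is the required $\lambda$. ∎

## 6. Proof of Theorem 2

The next lemma will handle vertices with equal values of $y$.

**Lemma 8.** *Let $T$ be a set of thin vertices, and let $P\subseteq T$. Let $\lambda$ be a weighting of 2-connected subgraphs, and put $\Lambda=\sum_K\lambda_Kc(K)$. For $A\subseteq T$, let $f(A)$ be the weight of the subgraphs that meet both $A$ and $T\setminus A$. Suppose $f(A)\ge1$ for every nonempty $A\subseteq T\setminus P$.*

*Then one can find 2-connected subgraphs of total cost at most $6\Lambda$ that cover $T\setminus P$ and each contain a vertex of $P$.*

*Proof.* The function $f$ is a hypergraph cut function, so it is symmetric and submodular. Take its Gomory–Hu tree. Call the components left after deleting the tree edges of value less than $1/2$ *classes*.

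Let $s,t$ lie in the same class. Consider the incidence network between $T$ and the subgraphs, where $K$ has capacity $\lambda_K$. By max-flow min-cut, it carries an $s$–$t$ flow of value $1/2$. This flow gives a probability distribution over chains of subgraphs from $s$ to $t$ that uses each $K$ with probability at most $2\lambda_K$.

Consecutive subgraphs in a chain share a thin vertex. The union of a chain is thus 2-connected and contains a cycle through $s$ and $t$. By (T1), we find a subgraph $F$ of cost at most $4\Lambda$ in which any two vertices of a class lie on a common cycle.

The classes form a tree, which we root arbitrarily. Let $A$ be a class disjoint from $P$, and let $S_A$ be the union of $A$ and its descendants. We have $f(A)\ge1$ and $f(S_A)<1/2$. Hence there is weight more than $1/2$ on subgraphs $K$ that meet $A$, meet a proper descendant of $A$, and satisfy $V(K)\cap T\subseteq S_A$.

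For each such class $A$, add the cheapest of these subgraphs to $F$. A subgraph qualifies for at most one class, namely the highest class it meets. So the additions cost at most $2\Lambda$.

A thin vertex lies in at most one 2-connected block of $F$. By induction from the leaves of the class tree, each vertex of $T\setminus P$ now lies in a 2-connected block that meets $P$. Output these blocks. They are edge-disjoint, so their total cost is at most $6\Lambda$. ∎

We next prove Theorem 2 for thin vertices. The conditional sampling is in the spirit of Garg, Konjevod and Ravi [15].

**Lemma 9.** *If $y$ is supported on thin vertices, Theorem 2 holds with the constant $\beta=15044$.*

*Proof.* Round each positive $y_v$ up to a power of two, called the *level* of $v$. We keep the name $y$ for the rounded vector. Then $(2x,y)$ is a fractional solution.

Order the vertices by nonincreasing $y$, with $r$ first, and apply Lemma 7. The level of a subgraph $K$ is the level of its first vertex. Let $\Lambda_p$ be the sum of $\lambda_Kc(K)$ over the subgraphs of level $p$. Then $\sum_p\Lambda_p\le940\,c(x)$.

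A vertex $v$ of level $p<1$ is a *portal* if the subgraphs of level greater than $p$ that contain $v$ have weight at least $p/2$.

Let $A$ be a nonempty set of non-portals of level $p<1$, and let $v$ be its first vertex. The level-$p$ subgraphs with $v\in V^-(K)$ have weight at least $p/2$. The first vertex of each of them has level $p$ and lies outside $A$. So Lemma 8 applies to the vertices and subgraphs of level $p$, with weights $2\lambda/p$ and with the portals as $P$. It gives 2-connected *groups* of total cost at most $12\Lambda_p/p$. They cover the non-portals of level $p$, and each contains a portal of level $p$.

Initially, let $H$ be a rooted subgraph of cost at most $4c(x)$ containing all vertices of level 1. To find it, apply (T1) to the pairs $\{r,v\}$ and keep the block of $r$.

Process the levels that occur in decreasing order. We maintain, for every portal $v$,
$$\Pr[v\in H]\ge\min\Big(y_v,\ 2\sum\lambda_K\Big).\tag{8}$$
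The sum runs over the already processed subgraphs $K$ that contain $v$ and have level greater than $y_v$. At level $p$ we perform two operations.

**(a) Add the groups, if $p<1$.** By (8), each portal of level $p$ is in $H$ with probability at least $p$. For each group, choose such a portal $s$ in it. Conditional on $s\in H$, add the group with probability $p/\Pr[s\in H]$.

The expected cost is at most $12\Lambda_p$. Every vertex of level $p$ is now in $H$ with probability at least $p$.

**(b) Process the subgraphs $K$ of level $p$ one at a time.** Let $s$ be the first vertex of $K$, and let $\theta=\Pr[s\in H]\ge p$. Conditional on $s\in H$, add $K$ with probability $\min(1,4\lambda_K/\theta)$, using a fresh coin. The expected cost is at most $4\lambda_Kc(K)$.

Suppose $v\in K$ is a portal of lower level with $\Pr[v\in H]<y_v$. Since $y_v\le p/2$, we have $\Pr[s\in H,\ v\notin H]\ge\theta/2$. So $\Pr[v\in H]$ increases by at least
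$$\min(\theta/2,\,2\lambda_K)\ge\min(y_v,\,2\lambda_K).$$
This preserves (8).

Each added subgraph shares a thin vertex with $H$, so $H$ stays rooted. The total expected cost is at most $4c(x)+16\sum_p\Lambda_p\le15044\,c(x)$. ∎

**Proof of Theorem 2.** We first obtain the weaker marginals $y_v/2$. Order the vertices by nonincreasing $y$, with $r$ first, and apply Lemma 7. Put
$$\eta_K=\max\{y_v:v\in V^-(K)\},$$
and discard the subgraphs with $\eta_K=0$. At least two vertices of $K$ have $y$-value at least $\eta_K$.

Build a random family $\mathcal S$ by considering the subgraphs one at a time and selecting $K$ with probability $\min(1,\lambda_K/\eta_K)$. Then
$$\mathbb E\sum_{K\in\mathcal S}\eta_Kc(K)\le470\,c(x).$$
Let $M_v=\max\{\eta_K:K\in\mathcal S,\ v\in K\}$, with $\max\varnothing=0$. Suppose $v\in V^-(K)$ and $\mathbb EM_v<y_v/2$ just before $K$ is considered. Then $\mathbb EM_v$ increases by at least
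$$\min(1,\lambda_K/\eta_K)\,(\eta_K-\mathbb EM_v)\ge\tfrac12\min(y_v,\lambda_K).$$
Hence at the end $\mathbb EM_v\ge y_v/2$ for all $v\ne r$.

Fix an outcome $\mathcal S$. Choose a thin vertex $m_K$ in each $K\in\mathcal S$, taking $m_K=r$ if $r\in K$. Such a vertex exists because every input edge was subdivided. With $\chi^K$ the edge incidence vector of $K$, define
$$x^*=2x+\sum_{K\in\mathcal S}\eta_K\chi^K,\qquad y^*_r=1,\qquad y^*_u=\max\{\eta_K:m_K=u\}\quad(u\ne r).$$

This is a fractional solution. Indeed, suppose $r\notin K$, and take distinct $s,s'\in K$ with $y_s,y_{s'}\ge\eta_K$. Draw cycles $C$ and $C'$ from $\mu_s/y_s$ and $\mu_{s'}/y_{s'}$. Their union is 2-connected because $r$ is thin, and it shares two vertices with $K$. So $K\cup C\cup C'$ contains a cycle through $r$ and $m_K$. The distribution of this cycle, scaled by $\eta_K$, has load at most $2x+\eta_K\chi^K$.

Apply Lemma 9 to $(x^*,y^*)$, obtaining $H$. Then, for each $K\in\mathcal S$, add $K$ on an event of probability $\eta_K$ contained in the event $m_K\in H$. The result is rooted, and $\Pr[v\in H\mid\mathcal S]\ge M_v$. Averaging over $\mathcal S$,
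$$\Pr[v\in H]\ge y_v/2,\qquad\mathbb E\,c(H)\le(472\beta+470)\,c(x).\tag{9}$$

To remove the factor $1/2$, let $U=\{v:y_v\ge1/2\}$. By (T1) applied to $2x$, we find a rooted subgraph $H_0$ that contains $U$ and costs at most $4c(x)$. Let $y'=2y$ outside $U$, $y'=0$ on $U\setminus\{r\}$, and $y'_r=1$. Apply (9) to the fractional solution $(2x,y')$ and add $H_0$.

Every marginal is now at least $y_v$. The expected cost is at most $\big(2(472\beta+470)+4\big)c(x)\le\alpha\,c(x)$. ∎

## 7. Pruning with constant loss

The pruning step of [1] loses a factor $\log k$. The next lemma avoids this loss. It combines the cluster merging of [1] with covers by even subgraphs. The closely related nowhere-zero flows were used for edge-connectivity in [4].

**Lemma 10.** *Let $L>0$, and let $H$ be a 2-connected subgraph of $G$. Suppose every edge $e$ of $H$ lies on a cycle $C_e$ of $G$ through $r$ with cost at most $L$. Then in polynomial time one can cover $H$ by at most $1+8c(H)/L$ rooted subgraphs, each of cost at most $13L$.*

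*Proof.* If $c(H)\le L$, use $H\cup C_e$ for any edge $e$ of $H$. So assume $c(H)>L$.

**Merging.** Maintain a partition of $E(H)$ into *parts* of cost at most $L$, each a single edge or 2-connected. Start with single edges. There are always at least two parts.

Expand $H$ as in Section 3. At each vertex $v$ that meets at least two parts, let $\mathcal L_v$ be the partition of its flags according to the parts. At other vertices, let $\mathcal L_v$ be empty. Any two edges of $H$ lie on a common cycle, so by (E1) the expansion is bridgeless.

Every part meets another part at some vertex. Thus (T3) and (E2) give a family $\mathcal C$ of cycles of $H$, of total cost at most $3c(H)$, such that for every part some cycle has an edge in that part and an edge outside it.

Form the *overlap graph* on the parts and the cycles of $\mathcal C$, joining two of them when they share an edge. Each component contains at least two parts. The union of its parts contains its cycles and is 2-connected.

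If one of these unions costs at most $L$, make it a single part and repeat. The number of parts decreases, so this terminates. At the end, the overlap graph has at most $c(H)/L$ components.

**Cutting long cycles.** Cut each $Z\in\mathcal C$ of cost greater than $2L$ greedily into paths of cost at most $2L$, all but one of which cost at least $L$. There are at most $2c(Z)/L$ paths. Replace a path $P$ with end edges $e,f$ by the rooted subgraph $P\cup C_e\cup C_f$, which costs at most $4L$.

Call these subgraphs, the uncut cycles, and the parts *tiles*. Each tile costs at most $4L$. Their total cost is at most $c(H)+8\cdot3c(H)=25c(H)$. The tiles replacing a cycle cover it and share the edges at $r$. So the overlap graph of the tiles still has at most $c(H)/L$ components.

**Grouping tiles.** A tree with node weights at most $M$ and total weight $S$ can be covered by at most $1+S/M$ subtrees of weight at most $3M$. To see this, root the tree and take a deepest node $u$ whose proper descendants weigh at least $M$. Each child subtree of $u$ weighs less than $2M$, so some set of child subtrees has total weight in $[M,2M)$. Output these together with $u$, delete them while keeping $u$, and repeat. The final remainder weighs less than $2M$.

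Apply this with $M=4L$ to a spanning tree of each component of the overlap graph. The number of subtrees is at most
$$\frac{c(H)}L+\frac{25c(H)}{4L}\le\frac{8c(H)}L.$$
The tiles of one subtree are connected through shared edges. Their union is therefore a single edge or 2-connected, and it costs at most $12L$. Add $C_e$ for one edge $e$ of $H$ in this union. ∎

## 8. Proofs of the main results

**Proof of Theorem 1.** Guess an edge of an optimal solution, or use the prescribed edge, and let $r$ be its subdivision vertex. Subdivision vertices have weight zero.

If $\mathrm{OPT}=0$, take the block of $r$ in the zero-cost subgraph. Otherwise, by trying powers of two, assume $\mathrm{OPT}\le L\le2\,\mathrm{OPT}$.

Using minimum-cost flows, delete every edge that lies on no cycle through $r$ of cost at most $L$. Then delete isolated vertices. The optimal solution and all such cycles survive. The two halves of an input edge are kept or deleted together.

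Solve the LP to find a fractional solution with $\sum_vw_vy_v\ge Q$ and $c(x)\le L$. Define $U$, $H_0$ and $y'$ as at the end of Section 6, so that $c(H_0)\le4L$. Let $Q'=Q-w(U)$. If $Q'\le0$, return $H_0$.

Otherwise let $w'$ be $w$ set to zero on $U$. Theorem 2 applied to $(2x,y')$ gives
$$\mathbb E\,w'(H)\ge2Q',\qquad \mathbb E\,c(H)\le2\alpha L.$$
So some $H$ in the support satisfies
$$w'(H)\ge Q'\Big(1+\frac{c(H)}{2\alpha L}\Big).\tag{10}$$
By Lemma 10, cover $H$ by $N$ rooted subgraphs of cost at most $13L$ each, where
$$N\le1+\frac{8c(H)}L\le16\alpha\Big(1+\frac{c(H)}{2\alpha L}\Big).$$

Assign each vertex of $H$ to one of these subgraphs that contains it. Keep the $16\alpha$ subgraphs with the largest assigned $w'$-weight, or all of them if there are fewer. By (10), their assigned weight is at least $\min(1,16\alpha/N)\,w'(H)\ge Q'$.

Their union with $H_0$ is 2-connected and has weight at least $Q$. Its cost is at most $(4+208\alpha)L<10^{10}\,\mathrm{OPT}$. Undo the subdivision, and return the cheapest solution over all guesses. ∎

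**Proof of Corollary 3.**

(1) Replace each input vertex $v$ by a zero-cost clique on $\deg(v)+3$ vertices. Attach the edges of $v$ to distinct clique vertices, and put the weight $w_v$ on one clique vertex. A 2-edge-connected subgraph, together with its cliques, becomes 2-connected. Conversely, a 2-connected subgraph containing an input edge contracts to a 2-edge-connected subgraph of the same cost and at least the same weight. Apply Theorem 1 with each input edge prescribed in turn.

(2) Minimize $c(x)+\sum_v\pi_v(1-y_v)$ over fractional solutions and apply Theorem 2. The stated inequality holds in expectation, and hence for some subgraph in the support.

(3) Let $C^*$ be an optimal cycle. Guess its largest terminal weight $W$, and treat heavier terminals as non-terminals. Let $w_0>0$ be the smallest terminal weight. Guess $Q=2^j(W+w_0)$, with $j\ge0$, such that $Q\le w(C^*)\le2Q$.

Theorem 1 gives a 2-connected subgraph whose cost-to-weight ratio is $O(c(C^*)/w(C^*))$. It has at least two terminals because $Q>W$. Chekuri and Korula [1, Theorem 1.3 of the arXiv version] show how to find, in any such graph and in polynomial time, a cycle with at least two terminals and no larger ratio. ∎
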